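\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\title{The Goldbach exceptional set:\\ a polylogarithmic bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write \(E(X)\) for the number of even integers in \([4,X]\) with no
representation as a sum of two primes. We prove that the Riemann
hypothesis for Dirichlet \(L\)-functions implies
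\[
 E(X)\ll(\log X)^C
\]
for an absolute constant \(C\). Since Hardy and Littlewood (1924), the
bound available in the literature under this hypothesis has been
\(X^{1/2+o(1)}\). The formal proof of the hypothesis announced in
November 2026 supplies the input we need. The same estimate holds for
differences of two primes. Our argument does not use exponential sums
over primes on minor arcs. It rests on the fact that two bilinear sums
of slightly different shapes are almost uncorrelated, on average over
the differences of an arbitrary set of polylogarithmic size.
\end{abstract}

\section{Introduction and results}

Put
\[
 E(X)=\#\{4\leq n\leq X:\ n\text{ is even and is not a sum of two primes}\}.
\]
Goldbach's conjecture states that \(E(X)=0\) for all \(X\).

Let GRH denote the assertion that all nontrivial zeros of all Dirichlet
\(L\)-functions have real part \(1/2\). Hardy and Littlewood \cite{HL}
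deduced from GRH that \(E(X)\ll_\eps X^{1/2+\eps}\), and Goldston
\cite{Goldston} replaced \(X^\eps\) by a power of \(\log X\). The first
unconditional power saving is due to Montgomery and Vaughan \cite{MV},
and Pintz \cite{P2} reached the exponent \(0.72\). Using a fixed
zero-free half-plane, Pintz and Alth\"ofer \cite{PA} obtained
\(7/12+\eps\). Li and Liu \cite{LiLiu} then proved
\(E(X)\ll X^{1/2}(\log X)^{100}\) from the half-plane
\(\operatorname{Re}s>7/8\). These arguments all go through the fourth
moment of the prime exponential sum on the minor arcs.

Much thinner sets can be treated when their shape is known in advance.
On the Riemann hypothesis, every interval of length \(O(\log^2X)\) near
\(X\) contains a sum of two primes \cite{Katai,MV}; see also
\cite{KPP,P3}. We show that a bound of this quality holds for
\emph{every} set of even integers.

\begin{theorem}[A polylogarithmic bound]\label{thm:main}
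Assume GRH. There is an absolute constant \(C\) such that
\begin{equation}\label{eq:main}
 E(X)\ll(\log X)^C .
\end{equation}
\end{theorem}

\begin{corollary}[Application of the announced proof of GRH]
On invoking the theorem announced by Alp\"oge \cite{Alpoge}, the bound
\eqref{eq:main} holds with no hypothesis.
\end{corollary}

We have not checked \cite{Alpoge}, and for that reason we keep GRH as a
stated assumption. Apart from GRH, the proof uses only classical results.

Theorem~\ref{thm:main} is contained in the following statement. Let
\(r_+(n)\) count the primes \(p\leq n/2\) for which \(n-p\) is prime, and
let \(r_-(n)\) count those for which \(n+p\) is prime.

\begin{theorem}[Sums and differences]\label{thm:count}
Assume GRH. There are absolute constants \(c_0,C>0\) such that
\begin{equation}\label{eq:count}
 \min\{r_+(n),r_-(n)\}\geq\frac{c_0\,n}{(\log n)^2\log\log n}
\end{equation}
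for all even \(n\in[4,X]\), with \(O((\log X)^C)\) exceptions.
\end{theorem}

Two consequences are immediate.

\begin{corollary}\label{cor:thin}
Assume GRH.
\begin{enumerate}
\item[(a)] Let \(n\) be large, and let \(\mathcal B\subset[0,n-4]\) be any
set of at least \((\log n)^{C+1}\) integers of the same parity as \(n\).
Then \(n=p+p'+b\) with primes \(p,p'\) and some \(b\in\mathcal B\).
\item[(b)] Let \(\phi\in\mathbb Z[x]\) be nonconstant with positive leading
coefficient. Then \(2\phi(m)\) is a sum of two primes for all but
\(O_\phi((\log M)^C)\) positive integers \(m\leq M\).
\end{enumerate}
\end{corollary}

Part (a) gives the three primes theorem with the third prime taken from
any prescribed set of polylogarithmic size. It also contains Linnik's
theorem \cite{Linnik} on two primes and boundedly many powers of two.
In part (b), Alth\"ofer, Chen, Perelli and Pintz \cite{ACPP} obtained
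\(M^{\alpha_k+o(1)}\) exceptions in degree \(k\geq2\), with
\(1/2\leq\alpha_k<1\).

We do not prove Goldbach's conjecture, and we do not obtain an asymptotic
formula for \(r_\pm(n)\). The constant \(C\) is effective but very large.

Here is the idea. Average over a set \(\mathcal E\) of exceptions. A sieve
and Cauchy's inequality lead to sums over the solutions of
\[
 ab-pc=h,\qquad h\in\mathcal E-\mathcal E,
\]
where \(a\asymp A\) and \(p\asymp AL\) are primes. A sieve bound disposes of
small ratios \(L\). For larger \(L\), the solutions with given \((a,c)\) lie
on a line containing about \(L\) lattice points. Two points \((p,b)\) and
\((p',b')\) that are \(k\) steps apart on it satisfy
\[
 p'b-pb'=kh,\qquad p\equiv p'\pmod k .
\]
The shifts \(kh\) now run through an arithmetic progression, whatever
\(\mathcal E\) may be, and GRH controls such an average. The price is the
congruence \(p\equiv p'\). We remove it with the large sieve, after showing
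that averages over \(\mathcal E\) cannot detect the prime factors of an
integer below \(X^{1/4-\eta}\).

Several ingredients come from elsewhere. The minorant is of Harman's type
\cite{Harman}. Lemma~\ref{lem:box} uses the box-norm argument of Green and
Tao \cite{GT} and of Conlon, Fox and Zhao \cite{CFZ}.
Lemma~\ref{lem:AP} is a variant of the variance bounds of Selberg
\cite{Selberg} and of Saffari and Vaughan \cite{SV}. Determinant
equations are also central to the recent papers \cite{Lichtman,HLWW},
where the extra averaging comes from small prime factors.

\section{Sieve weights and averages over a sparse set}

Throughout, \(X\) is large, \(\LL=\log X\) and \(e(t)=\exp(2\pi it)\).
Let \(\psi_v(n)\) be \(1\) if \(n\) has no prime factor \(\leq v\), and
\(0\) otherwise.

The letter \(\mathcal E\) denotes a set of \(K\) even integers, all congruent
modulo \(3\), contained either in \((X,2X]\) or in \([-2X,-X)\). The second
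case serves for differences. The symbol \(\EE\) is the average over
independent uniform elements \(N,N',\ldots\) of \(\mathcal E\). Note that
\(|N-N'|\leq X\).

\subsection{The classical inputs}

On GRH, for every character \(\chi\bmod q\), real \(t\) and \(x\geq2\),
\begin{equation}\label{eq:GRH}
 \sum_{p\leq x}\chi(p)p^{-it}\log p
 =\one_{\chi\text{ principal}}\frac{x^{1-it}}{1-it}
 +O\bigl(x^{1/2}\log^2(qx(|t|+2))\bigr).
\end{equation}
This follows from the explicit formula for \(L(s+it,\chi)\) truncated at
height \(x\); compare \cite[Chapter~5]{IK}. With \(t=0\) it gives the prime
number theorem in each reduced class modulo \(q\), with error
\(O(x^{1/2}\log^2qx)\).

We use the fundamental lemma of the sieve \cite[Lemma~6.8]{FI} as follows.
Let \(\mathcal P\) be a set of primes \(\leq v\), and let \(D=v^s\) with
\(s\geq30\). There are real weights \(\lambda_d^\pm\) with
\(|\lambda_d^\pm|\leq1\), supported on squarefree \(d\leq D\) composed of
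primes in \(\mathcal P\), such that
\begin{equation}\label{eq:FL}
 \begin{gathered}
 \sum_{d\mid n}\lambda_d^-\leq
 \one_{p\nmid n\text{ for all }p\in\mathcal P}\leq\sum_{d\mid n}\lambda_d^+,\\
 \sum_d\lambda_d^\pm g(d)
 =\bigl(1+O(e^{-s})\bigr)\prod_{p\in\mathcal P}(1-g(p)).
 \end{gathered}
\end{equation}
Here \(g\) is any multiplicative function with
\(0\leq g(p)\leq\min(2/3,3/p)\). We call \(D\) the level.

We also need two mean value estimates; see \cite[Chapters~7 and~9]{IK}.
For \(U\geq1\),
\begin{equation}\label{eq:MVT}
 \sum_{\chi\bmod q}\int_{-U}^U
 \Bigl|\sum_{n\leq B}a_n\chi(n)n^{-it}\Bigr|^2\dd t
 \ll(qU+B)\sum_{n\leq B}|a_n|^2 .
\end{equation}
If the points \(\theta_j\) are \(\delta\)-spaced modulo one and \(P\geq1\), then
\begin{equation}\label{eq:LS}
 \sum_{P<a\leq2P}\Bigl|\sum_jc_je(\theta_ja)\Bigr|^2
 \ll(P+\delta^{-1})\sum_j|c_j|^2 .
\end{equation}

\subsection{Replacing divisibility by its probability}

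The first lemma is unconditional and needs no structure in \(\mathcal E\).

\begin{lemma}\label{lem:box}
Let \(k,k'\) be positive integers with \(kX,k'X\leq Z\leq X^2\), let
\(J\subset[-Z,Z]\) be an interval not containing \(0\), and let
\(2\leq v,D\leq X\). Put
\[
 \Xi(n)=\one_J(n)\Bigl(\sum_{r\mid n}\xi_r\Bigr)
        \sum_d\lambda_d\Bigl(\one_{d\mid n}-\frac1d\Bigr).
\]
Here \(|\xi_r|,|\lambda_d|\leq1\), the \(\xi_r\) are supported on squarefree
\(r\leq v\), and the \(\lambda_d\) on squarefree \(d\leq D\) with
\(\psi_v(d)=1\). Then, for all functions \(g,g'\) on \(\mathbb Z\) bounded
by \(1\),
\[
 \sum_n\Xi(n)\,\EE g(n-kN)\,\EE g'(n-k'N')
 \ll Z\LL^8\Bigl(\frac1K+\frac1v+\frac{(vD)^4}Z\Bigr)^{1/4}.
\]
\end{lemma}

\begin{proof}
Call the sum \(\Sigma\). The substitution \(n=x+kN+k'N'\) gives
\[
 \Sigma=\sum_{|x|\leq5Z}\EE\,\Xi(x+kN+k'N')\,g(x+k'N')\,g'(x+kN).
\]
For fixed \(x\), the factor \(g\) depends only on \(N'\), and \(g'\) only on
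\(N\). Two applications of Cauchy's inequality, followed by H\"older's
inequality in \(x\), yield
\begin{equation}\label{eq:box}
 |\Sigma|^4\ll Z^3\,\EE\sum_x
 \Xi(x+s_1)\overline{\Xi(x+s_2)}\,\overline{\Xi(x+s_3)}\,\Xi(x+s_4),
\end{equation}
where \(s_1,\dots,s_4\) are the numbers \(kN_i+k'N_j'\) with
\(i,j\in\{1,2\}\).

Two of the \(s_i\) coincide with probability at most \(4/K\). Since
\(\Xi(n)\ll\tau(|n|)\LL\), the sum over \(x\) is always \(O(Z\LL^{19})\).

Now let the \(s_i\) be distinct, and expand the four factors. For given
\(r_1,\dots,r_4\) and \(d_1,\dots,d_4\), we must sum
\[
 \prod_{i=1}^4\one_{r_i\mid x+s_i}\cdot
 \prod_{i=1}^4\Bigl(\one_{d_i\mid x+s_i}-\frac1{d_i}\Bigr)
\]
over an interval. The result is the length of the interval times the mean
value, plus \(O(1)\). These errors total \(O((vD)^4)\). The two products have
coprime periods, so the mean value factors. The means of the first product
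sum to at most \(\prod_{p\leq v}(1+15/p)\ll\LL^{15}\).

The mean of the second product vanishes if \((d_1,d_2d_3d_4)=1\). Otherwise
some prime \(p_0>v\) divides \(d_1\) and some \(d_j\) with \(j>1\). Multiply
out the product. The mean of each of its sixteen terms is, up to sign, a
product over the primes \(p\mid d_1d_2d_3d_4\) of factors at most \(1/p\).
The factor at \(p_0\) is at most \(p_0^{-2}\) unless \(p_0\mid s_1-s_j\).
So the absolute values of these means sum to
\[
 \ll\prod_{p\leq D}\Bigl(1+\frac{15}p\Bigr)
 \sum_{j=2}^4\sum_{p_0>v}
 \Bigl(\frac1{p_0^2}+\frac{\one_{p_0\mid s_1-s_j}}{p_0}\Bigr)
 \ll\frac{\LL^{16}}v .
\]
The right side of \eqref{eq:box} is therefore
\(\ll Z^3\bigl(Z\LL^{19}/K+Z\LL^{31}/v+(vD)^4\bigr)\).
\end{proof}

\section{Cancellation along short lines}\label{sec:lines}

Assume GRH from now on. In this section \(\eps,\eta,C_1>0\) are fixed,
\(X\) is large in terms of them, and implied constants may depend on
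\(\eps\). Put \(z=X^\eps\). Let \(L\) be an integer and \(A\) a real number with
\begin{equation}\label{eq:param}
 \LL^{200}\leq L\leq\LL^{C_1},\qquad K\geq L^{20},\qquad
 A\geq z,\qquad AL\leq X^{1/4-\eta}.
\end{equation}
Write
\[
 P=AL,\qquad B=\frac X{8A},\qquad Y=PB=\frac{XL}8 .
\]
The letters \(p,p'\) denote primes in \((P,2P]\). Let \(\beta\) be a real
function supported on \((B,4B]\), with \(|\beta|\leq6\psi_z\), such that
\begin{equation}\label{eq:SW}
 \sum_{\substack{b\in J\\ b\equiv j\ (\mathrm{mod}\ r)}}\beta(b)\ll Bz^{-1/5}
\end{equation}
for all intervals \(J\), all \(r\leq z^{1/2}\) and all \(j\). Define
\[
 \mathcal D(h)=\sum_{A<a\leq2A}\ \sum_{\substack{c\in\mathbb Z\\(a,c)=1}}
 \Bigl|\sum_{\substack{p,\,b\\ab-pc=h}}\beta(b)\Bigr| .
\]
For \(|h|\leq X\), only \(O(X/L)\) pairs \((a,c)\) contribute, and each inner
sum has \(O(L)\) terms. We improve on the resulting bound \(O(X)\).

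\begin{proposition}\label{prop:lines}
Under these assumptions, \(\EE\,\mathcal D(N-N')\ll XL^{-1/40}\).
\end{proposition}

The proof uses the twisted convolutions
\[
 f_\theta(n)=\sum_{pb=n}e(\theta p)\beta(b).
\]
They are supported on \((Y,8Y]\) and satisfy \(f_\theta\ll\psi_z\). In
particular \(\|f_\theta\|^2\ll Y\), where \(\|\cdot\|\) is the norm of
\(\ell^2(\mathbb Z)\).

\subsection{A variance estimate in progressions}

\begin{lemma}\label{lem:AP}
Let \(\theta=j/r+u/P\), with integers \(j\) and \(1\leq r\leq L\), and real
\(|u|\leq L\). For \(0<|h|\leq X\),
\[
 \sum_n\Bigl|\sum_{i=1}^{4L}f_\theta(n+ih)\Bigr|^2
 \ll LYr^2(1+|u|)^2\LL^5 .
\]
\end{lemma}

\begin{proof}
Put \(q=|h|\). After splitting the range of \(i\) into \(O(1)\) parts, we may
replace \(4L\) by an integer \(\ell\asymp L\) with \(H=\ell q\leq Y/10\).

An integer in the support of \(f_\theta\) that is not coprime to \(q\) is
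divisible by a prime factor of \(q\) exceeding \(z\). There are
\(O(Y\LL/z)\) such integers. So the terms with \((n,q)>1\) contribute
\(O(\ell^2Y\LL/z)\), which is acceptable. By orthogonality, the other terms
contribute
\begin{equation}\label{eq:chars}
 \frac1{q\varphi(q)}\sum_{\chi\bmod q}
 \int|\Psi_\chi(x+H)-\Psi_\chi(x)|^2\dd x,
 \qquad \Psi_\chi(x)=\sum_{n\leq x}f_\theta(n)\chi(n).
\end{equation}

Only \(x\asymp Y\) matters here. Put \(T=Y/H\). The integrand is at most
\[
 \frac2H\int_{2H}^{3H}\bigl(|\Psi_\chi(x+v)-\Psi_\chi(x)|^2
 +|\Psi_\chi(x+v)-\Psi_\chi(x+H)|^2\bigr)\dd v .
\]
Substitute \(x+v=xe^\lambda\) in the first term and
\(x+v=(x+H)e^\lambda\) in the second, so that \(\lambda\asymp1/T\).
Plancherel's theorem in the variable \(\log x\) then bounds the integral in
\eqref{eq:chars} by
\[
 \ll Y\sup_{\lambda\asymp1/T}\int_0^\infty
 |\Psi_\chi(xe^\lambda)-\Psi_\chi(x)|^2\frac{\mathrm dx}x
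 \ll Y\int_{\mathbb R}|\mathcal P_\chi(t)\mathcal B_\chi(t)|^2
 \min(T^{-2},t^{-2})\dd t,
\]
where
\[
 \mathcal P_\chi(t)=\sum_pe(\theta p)\chi(p)p^{-it},\qquad
 \mathcal B_\chi(t)=\sum_b\beta(b)\chi(b)b^{-it}.
\]
Since \(q/\varphi(q)\ll\LL\), the expression \eqref{eq:chars} is
\begin{equation}\label{eq:Mellin}
 \ll\frac{\ell^2\LL}Y\sum_{\chi\bmod q}\int_{\mathbb R}
 |\mathcal P_\chi(t)\mathcal B_\chi(t)|^2\min(1,T^2/t^2)\dd t .
\end{equation}

Expand \(e(jp/r)\) in characters modulo \(r\), with coefficients at most one,
and remove \(e(up/P)/\log p\) by partial summation. Then \eqref{eq:GRH} gives
\[
 \mathcal P_\chi(t)\ll r(1+|u|)
 \Bigl(P^{1/2}\log^2\bigl(X(|t|+2)\bigr)+\frac{\delta_\chi P}{1+|t|}\Bigr),
\]
where \(\delta_\chi\) is \(1\) if the conductor of \(\chi\) divides \(r\), and
\(0\) otherwise.

For the first term, apply \eqref{eq:MVT} with \(U=T,2T,4T,\dots\). As
\(qT=Y/\ell\geq B\), its contribution to \eqref{eq:Mellin} is
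\[
 \ll\frac{\ell^2\LL}Y\,r^2(1+|u|)^2P\LL^4\cdot\frac Y\ell B
 =\ell Yr^2(1+|u|)^2\LL^5 .
\]

The second term occurs for at most \(r\) characters. Each agrees with a
character modulo \(r\) at all but \(O(B\LL/z)\) points of the support of
\(\beta\). By \eqref{eq:SW} and partial summation,
\(\mathcal B_\chi(t)\ll B\min\bigl(1,r(1+|t|)z^{-1/5}\bigr)\) for these
characters. Hence
\(\int|\mathcal B_\chi(t)|^2(1+|t|)^{-2}\dd t\ll rB^2z^{-1/5}\). Their
contribution is \(\ll YL^{O(1)}z^{-1/5}\ll Y\).
\end{proof}

\subsection{From lines to dilated shifts}

Fix a smooth function \(\Phi\geq0\), supported in \([1/2,3]\), with
\(\Phi\geq1\) on \([1,2]\). The integer solutions \((x,b)\) of \(ab-xc=h\) are
permuted by translation by \((a,c)\), and they form a single orbit when
\((a,c)=1\). Apply Cauchy's inequality to \(\mathcal D(h)\). Then insert the
weight \(\Phi(a/A)\), and add the squared sums over the orbits belonging to
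pairs with \((a,c)>1\). For \(|h|\leq X\) this gives
\begin{equation}\label{eq:CS}
 \mathcal D(h)^2\ll\frac XL\sum_{k\in\mathbb Z}\Gamma_k(h),\qquad
 \Gamma_k(h)=\sum_{a,c}\Phi\Bigl(\frac aA\Bigr)
 \sum_{\substack{p,\,p',\,b\\ab-pc=h\\p'=p+ka}}\beta(b)\beta(b+kc).
\end{equation}
We have \(\Gamma_{-k}=\Gamma_k\), and \(\Gamma_k=0\) for \(|k|>2L\). Given
\(a\) and \(p\), the integer \(b\) lies in one class modulo \(p\), because
\(0<a<p\). Since \(B\geq P\), it follows that
\begin{equation}\label{eq:trivial}
 \Gamma_k(h)\ll AB\ll X .
\end{equation}

Let \(1\leq k\leq2L\), and put \(b'=b+kc\). Then \(p'b-pb'=kh\) and
\(k\mid p'-p\). Conversely, these two conditions imply \(k\mid p(b'-b)\), and
hence \(k\mid b'-b\), since \(p\) is a prime exceeding \(k\). They therefore
determine integers \(a,c\) with \(ab-pc=h\). Thus
\[
 \Gamma_k(h)=\sum_{p'b-pb'=kh}\one_{k\mid p'-p}\,
 \Phi\Bigl(\frac{p'-p}{kA}\Bigr)\beta(b)\beta(b').
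\]
By Fourier inversion, for integers \(x\),
\[
 \one_{k\mid x}\,\Phi\Bigl(\frac x{kA}\Bigr)
 =\frac1L\sum_{j\bmod k}\int_{\mathbb R}
 \widehat\Phi\Bigl(\frac{ku}L\Bigr)
 e\Bigl(\Bigl(\frac jk+\frac uP\Bigr)x\Bigr)\dd u .
\]

Define a contraction \(S_k\) on \(\ell^2(\mathbb Z)\) by
\(S_kf(n)=\EE f(n+kN)\). It satisfies
\begin{equation}\label{eq:positive}
 \EE\sum_nf\bigl(n+k(N-N')\bigr)\overline{f(n)}=\|S_kf\|^2 .
\end{equation}
Grouping the variables as \(n=pb'\) and \(n+kh=p'b\), we obtain
\[
 \EE\,\Gamma_k(N-N')=\frac1L\sum_{j\bmod k}\int_{\mathbb R}
 \widehat\Phi\Bigl(\frac{ku}L\Bigr)\|S_kf_{j/k+u/P}\|^2\dd u .
\]

Put \(R=L^{1/20}\), so that \(R\geq\LL^{10}\). By \eqref{eq:trivial}, the terms
with \(|k|\leq L/R\) total \(O(Y/R)\). For \(k>L/R\) we have
\(\widehat\Phi(ku/L)\ll(|u|/R)^{-30}\), so the range \(|u|>R^2\) contributes
\(O(LYR^{-28})=O(Y/R)\) in all. Consequently
\begin{equation}\label{eq:Q}
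 \EE\,\mathcal D(N-N')^2\ll\frac XL
 \Bigl(\frac YR+\frac{R^2}L\sup_{|u|\leq R^2}Q(u)\Bigr),
 \qquad
 Q(u)=\sum_{k=1}^{2L}\sum_{j\bmod k}\|S_kf_{j/k+u/P}\|^2 .
\end{equation}
Fix \(|u|\leq R^2\), and write \(Q(u)=Q_0+Q_1\). Here \(Q_0\) contains the
terms in which \(j/k\) has reduced denominator at most \(R^3\).

\subsection{Small denominators}

Let \(\theta=j/r+u/P\) with \(r\leq R^3\). By \eqref{eq:positive},
\[
 \EE\sum_n\Bigl|\sum_{i=1}^{4L}f_\theta\bigl(n+i(N-N')\bigr)\Bigr|^2
 =\sum_{|k|<4L}(4L-|k|)\|S_kf_\theta\|^2
 \geq2L\sum_{k=1}^{2L}\|S_kf_\theta\|^2 .
\]
On the left, the terms \(N=N'\) contribute \(O(L^2Y/K)\), and
Lemma~\ref{lem:AP} applies to the others. So the last sum is
\(O(YR^{10}\LL^5)\). There are at most \(R^6\) fractions \(j/r\), whence
\begin{equation}\label{eq:Q0}
 Q_0\ll YR^{16}\LL^5\ll LY/R^3 .
\end{equation}

\subsection{Large denominators}

Index the \(O(L^2)\) terms of \(Q_1\) by \(i\), and put
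\[
 \theta_i=\frac{j_i}{k_i}+\frac uP,\qquad
 g_i=S_{k_i}f_{\theta_i},\qquad
 G_i(n)=\EE\,\overline{g_i(n-k_iN)} .
\]
Then \(g_i\ll1\), \(\|G_i\|\leq\|g_i\|\), and
\[
 Q_1=\sum_i\|g_i\|^2=\sum_i\sum_nf_{\theta_i}(n)G_i(n)
 =\sum_{p,b}\beta(b)\sum_ie(\theta_ip)G_i(pb).
\]
Cauchy's inequality gives
\begin{equation}\label{eq:Q1CS}
 Q_1^2\ll Y\sum_{Y<n\leq8Y}\sum_p\one_{p\mid n}
 \Bigl|\sum_ie(\theta_ip)G_i(n)\Bigr|^2 .
\end{equation}

Replace \(\one_{p\mid n}\) by \(1/p\). This changes the double sum by
\[
 \sum_{i,i'}\sum_{Y<n\leq8Y}G_i(n)\overline{G_{i'}(n)}
 \sum_pe\bigl((\theta_i-\theta_{i'})p\bigr)
 \Bigl(\one_{p\mid n}-\frac1p\Bigr).
\]
For each pair \(i,i'\), apply Lemma~\ref{lem:box} with \(Z=2LX=16Y\),
\(v=L^{20}\), \(D=2P\) and \(\xi_r=\one_{r=1}\). By \eqref{eq:param}, we have
\((vD)^4/Z\leq X^{-\eta}\). The change is therefore
\(\ll L^4\cdot Y\LL^8L^{-5}\ll Y\).

After the replacement, \(p\) and \(n\) are independent variables, and we may
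extend the sum over \(p\) to all integers in \((P,2P]\). The distinct values
of \(\theta_i\) are \((2L)^{-2}\)-spaced. Each occurs at most \(2L/R^3\) times,
because \(k_i\) must be a multiple of the reduced denominator. By
\eqref{eq:LS} and Cauchy's inequality,
\[
 \sum_n\frac1P\sum_{P<a\leq2P}\Bigl|\sum_ie(\theta_ia)G_i(n)\Bigr|^2
 \ll\frac L{R^3}\sum_i\|G_i\|^2\leq\frac L{R^3}Q_1 .
\]
Thus \eqref{eq:Q1CS} becomes \(Q_1^2\ll LYR^{-3}Q_1+Y^2\), and so
\(Q_1\ll LY/R^3\). Together with \eqref{eq:Q} and \eqref{eq:Q0}, this gives
\[
 \EE\,\mathcal D(N-N')^2\ll\frac{XY}{LR}\ll X^2L^{-1/20},
\]
which proves Proposition~\ref{prop:lines}. \qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:count}}

We choose three absolute constants in order: a small \(\eta>0\), then a small
\(\eps\in(0,\eta/300)\), then a large integer \(M\). The variable \(X\) is large
in terms of all three. In this section implied constants are absolute unless
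a subscript indicates otherwise. Set
\[
 z=X^\eps,\qquad w=\LL^{100},\qquad
 G=\lceil\log_2(w^{200})\rceil,\qquad K=2^{20MG},
\]
where \(\log_2\) is the logarithm to base two. Then \(K\) is bounded by a fixed
power of \(\LL\).

\subsection{A weighted count of representations}

Let \(V=\prod_{p\leq w}(1-1/p)\asymp1/\log\LL\). Let \(\omega_p\) be the number
of classes modulo \(p\) occupied by \(0,N,N'\), and put
\[
 \sigma(N,N')=V^{-3}\prod_{p\leq w}\Bigl(1-\frac{\omega_p}p\Bigr),
 \qquad \sigma=\EE\,\sigma(N,N').
\]
Our conditions on \(\mathcal E\) give \(\omega_2=1\) and \(\omega_3\leq2\). Hence
\(\sigma\gg1\).

Let \(\vartheta(m)=\log|m|\) if \(|m|\) is prime, and \(\vartheta(m)=0\) otherwise.
For a function \(f\) on \(I=(X/4,X/2]\), define
\[
 \MM(f)=\EE\sum_{n\in I}f(n)\,\vartheta(N-n)\,W(N-n),\qquad
 W(m)=V^{-1}\,\EE\,\psi_w(N'-m).
\]
The number \(\sigma\) need not be bounded, since \(\mathcal E\) may be badly
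distributed modulo small primes. The weight \(W\) makes the same factor
\(\sigma\) appear in the main term and in every error term. We shall prove
\begin{equation}\label{eq:goal}
 \MM(\one_{\mathbb P})\geq\frac{\sigma X}{10\LL},
\end{equation}
where \(\mathbb P\) is the set of primes.

We compare \(\MM\) with an ordinary sum by means of
\[
 \Delta(f)=\MM(f)-\sigma\sum_{n\in I}f(n).
\]

\begin{lemma}\label{lem:typeI}
For each \(q\leq X^{1/2-\eta}\), let \(c_q\) be a step function on \(I\) with at
most \(z\) steps and \(|c_q|\leq3\). If
\(f(n)=\psi_z(n)\sum_{q\mid n}c_q(n)\), then
\[
 \Delta(f)\ll\eps^{-2}e^{-\eta/(4\eps)}\,\frac{\sigma X}\LL .
\]
\end{lemma}

\begin{proof}
Only \(q\) with \(\psi_z(q)=1\) occur, and their reciprocals sum to
\(O(1/\eps)\). Fix \(N,N'\). The terms with \((q,N)>1\) contribute
\(X\LL^{O(1)}/z\), so suppose \((q,N)=1\). Let \(J\) be an interval on which
\(c_q\) is constant.

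We sift the primes \(|m|\) with \(N-m\in J\) and \(m\equiv N\pmod q\). For
\(p\leq w\) we remove the classes \(N\) and \(N'\), of total density
\((\omega_p-1)/(p-1)\). For \(w<p\leq z\) we remove the class \(N\), of density
\(\one_{p\nmid N}/(p-1)\). Write \(V_z=\prod_{p\leq z}(1-1/p)\). The product in
\eqref{eq:FL} is
\[
 \sigma(N,N')\,V\,V_z\,\bigl(1+O(\LL/w)\bigr).
\]
Take the level \(X^{\eta/4}\), so that \(s=\eta/(4\eps)\), and bound the
remainders by \eqref{eq:GRH}. This gives
\[
 \frac1V\sum_{\substack{n\in J\\q\mid n}}
 \psi_z(n)\vartheta(N-n)\psi_w(N'-N+n)
 =\sigma(N,N')\frac{V_z|J|}q\bigl(1+O(e^{-s})\bigr)+O(X^{1/2+\eta/3}).
\]
The same sieve, applied to the integers, gives
\[
 \sum_{n\in J,\ q\mid n}\psi_z(n)
 =\frac{V_z|J|}q\bigl(1+O(e^{-s})\bigr)+O(X^{\eta/4}).
\]
Sum over \(q\) and \(J\), use \(V_z\ll1/(\eps\LL)\), and average over \(N,N'\).
The remainders total \(O(X^{1-\eta/2})\).
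\end{proof}

\subsection{The minorant}

Choose \(y\in(X^{1/4-\eta}/2,X^{1/4-\eta}]\) so that \(y/z\) is a power of two.
Put
\[
 \kappa(n)=1-\#\{p\mid n:\ y<p\leq X^{1/2-\eta}\},\qquad
 \rho=\kappa\psi_y .
\]
For small \(\eta\), an integer \(n\leq X\) has at most four prime factors
exceeding \(y\), so \(|\kappa(n)|\leq3\). On \(I\) we have
\begin{equation}\label{eq:minorant}
 \rho\leq\one_{\mathbb P}+\one_{\mathcal S},
\end{equation}
where \(\mathcal S\) consists of the products of two primes that both exceed
\(X^{1/2-\eta}\).

The set \(\mathcal S\) contributes little. Write its elements as \(qb\) with
\(X^{1/2-\eta}<q\leq X^{1/2}\), and fix \(q,N,N'\). Sift \(b\) by the classes
\(qb\equiv0,N,N-N'\) for \(p\leq w\), and by \(qb\equiv0,N\) for
\(w<p\leq X^{1/300}\). By \eqref{eq:FL} at level \(X^{1/10}\), there remain
\(O(\sigma(N,N')VX/(q\LL^2))\) values of \(b\). Since \(\sum1/q\ll\eta\),
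\begin{equation}\label{eq:S}
 \MM(\one_{\mathcal S})\ll\eta\,\sigma X/\LL .
\end{equation}

On \(I\), the function \(\rho\) equals \(1\) at primes. It is at least \(0\),
\(-2\) and \(-3\) at products of two, three and four primes respectively. By
the prime number theorem, the products of four primes exceeding \(y\) number
\(O(\eta|I|/\LL)\). The products of three such primes number
\((\mu_3+O(\eta))|I|/\LL\), where
\[
 \mu_3=\frac16\iint_{u_1,\,u_2,\,1-u_1-u_2\,\geq\,1/4}
 \frac{\mathrm du_1\dd u_2}{u_1u_2(1-u_1-u_2)}\leq\frac16 .
\]
Indeed, the triangle has area \(1/32\), and the integrand is at most \(32\).
For small \(\eta\) we conclude that
\begin{equation}\label{eq:mass}
 \sum_{n\in I}\rho(n)\geq\Bigl(\frac23-O(\eta)\Bigr)\frac{|I|}\LL
 \geq\frac X{8\LL}.
\end{equation}

\subsection{Reduction to bilinear sums}

Let \(A\) run through \(z,2z,4z,\dots,y/2\), and let \(\alpha_A\) be the indicator
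function of the primes in \((A,2A]\). Sorting integers by their least prime
factor gives, on \(I\),
\begin{equation}\label{eq:Buchstab}
 \rho=\kappa\psi_z-\sum_A\alpha_A*(\kappa\psi_{2A})+O(\rho_1),\qquad
 \rho_1=\sum_A\alpha_A*\alpha_A*\psi_z .
\end{equation}
Here \(*\) is Dirichlet convolution. The error accounts for integers whose two
smallest prime factors lie in the same range. By the sieve,
\begin{equation}\label{eq:rho1}
 \sum_{n\in I}\rho_1(n)\ll\frac X{\log z}\sum_A\frac1{\log^2A}
 \ll_\eps\frac X{\LL^2}.
\end{equation}

If \(ab\in I\) and \(A<a\leq2A\), then \(b\in(B,4B]\), where \(B=X/(8A)\). Divide
\((B,4B]\) into \(\lfloor z^{1/4}\rfloor\) equal intervals. On \((B,4B]\) put
\[
 \beta_A=\kappa\psi_{2A}-\gamma_A\psi_z,
\]
where \(\gamma_A\) is constant on each of these intervals and is chosen so that
\(\beta_A\) sums to zero there. We may take \(|\gamma_A|\leq3\), so that
\(|\beta_A|\leq6\psi_z\).

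We claim that \(\beta_A\) satisfies \eqref{eq:SW} for all \(r\leq z\). It is
supported on integers coprime to \(r\), so we may use characters modulo \(r\).
The principal character gives \(O(Bz^{-1/4})\) by construction. For a
nonprincipal character, write \(b=b_0p\), with \(p\) the largest prime factor
of \(b\). For fixed \(b_0\), the functions \(\kappa\psi_{2A}\) and \(\psi_z\) are
constant on each of \(O(1)\) ranges of \(p\). By \eqref{eq:GRH}, their
character sums over any subinterval of \((B,4B]\) are
\[
 \ll\sum_{b_0\leq4B/z}(B/b_0)^{1/2}\LL^2\ll Bz^{-1/2}\LL^2 .
\]
Summing over the \(z^{1/4}\) intervals proves the claim.

Put \(F_A=\one_I\cdot(\alpha_A*\beta_A)\). The claim with \(r=1\) gives
\(\sum_nF_A(n)\ll Xz^{-1/5}\). Lemma~\ref{lem:typeI} applies to
\(\kappa\psi_z\), to \(\sum_A\alpha_A*(\gamma_A\psi_z)\) and to \(\rho_1\).
Combining it with \eqref{eq:minorant}--\eqref{eq:rho1}, we find
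\[
 \MM(\one_{\mathbb P})\geq
 \Bigl(\frac18-O(\eta)-O\bigl(\eps^{-2}e^{-\eta/(4\eps)}\bigr)\Bigr)
 \frac{\sigma X}\LL-\Bigl|\sum_A\MM(F_A)\Bigr| .
\]
Fix \(\eta\) and then \(\eps\) so that the bracket is at least \(1/9\). To prove
\eqref{eq:goal}, it now suffices to show that
\begin{equation}\label{eq:typeII}
 \sum_A\MM(F_A)\ll_\eps M^{-1/2}\,\frac{\sigma X}\LL
\end{equation}
and to take \(M\) large.

\subsection{Removing the second prime}

Divide the values of \(A\) into \(O(\LL/(MG))\) blocks, each consisting of at
most \(MG\) consecutive values. Let \(F\) be the sum of the \(F_A\) over one
block. Then \(F\ll_\eps1\). The function
\[
 F^*(m)=\EE\,F(N-m)
\]
is supported on the interval \(\mathcal J=\{m:X/2<\pm m\leq3X\}\), the sign
being that of \(\mathcal E\). Also \(\MM(F)=\sum_m\vartheta(m)W(m)F^*(m)\). The
sieve used in Lemma~\ref{lem:typeI}, with \(q=1\) and only the primes
\(p\leq w\), gives \(\sum_{m\in\mathcal J}\vartheta(m)W(m)^2\ll\sigma X\). Hence
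\begin{equation}\label{eq:CSprime}
 \MM(F)^2\ll\sigma X\sum_m\vartheta(m)F^*(m)^2 .
\end{equation}

Let \(\nu_0(m)=\sum_{r\mid m}\xi_r\) be the upper bound weight of
\eqref{eq:FL} for the primes up to \(w^{1/30}\), at level \(w\). Let
\(\nu_1(m)=\sum_{d\mid m}\lambda_d\) be the one for the primes in
\((w,X^{1/300}]\), at level \(X^{1/10}\). Both are nonnegative, and
\[
 \vartheta\ll\LL\,\nu_0\nu_1\quad\text{on }\mathcal J,\qquad
 \sum_d\frac{\lambda_d}d\ll\frac1{V\LL}.
\]
Lemma~\ref{lem:box}, with \(k=k'=1\), \(Z=3X\) and \(v=w\), allows us to replace
\(\nu_1\) by its mean value:
\begin{equation}\label{eq:dense}
 \sum_m\vartheta(m)F^*(m)^2
 \ll_\eps V^{-1}\sum_m\nu_0(m)F^*(m)^2+X\LL^{-16}.
\end{equation}
The sum on the right equals \(\sum_{A,A'}\mathcal C(A,A')\), taken over pairs in
the block, where
\[
 \mathcal C(A,A')=\EE\sum_m\nu_0(m)F_A(N-m)F_{A'}(N'-m).
\]

\begin{lemma}\label{lem:pairs}
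For \(A\leq A'\) in the same block,
\begin{align}
 \mathcal C(A,A')&\ll_\eps\sigma VX\LL^{-4}
   &&\text{in all cases},\label{eq:near}\\
 \mathcal C(A,A')&\ll_\eps X/w
   &&\text{if }A'/A\geq2^G.\label{eq:far}
\end{align}
\end{lemma}

\begin{proof}
Write \(N-m=ab\) and \(N'-m=pc\), with primes \(a\in(A,2A]\) and
\(p\in(A',2A']\), and put \(h=N-N'\). Since \(\nu_0\leq w\), the terms with
\(a\mid h\), including those with \(h=0\), contribute
\[
 \ll_\eps wX/K+wX\LL/z\ll X/w .
\]
This is acceptable in both estimates. In the remaining terms, \(a\neq p\) and
\((a,c)=1\).

\paragraph{The sieve bound.}
Fix \(N,N',a,p\). It is enough to prove
\begin{equation}\label{eq:three}
 \sum_{\substack{m\in\mathcal J\\a\mid N-m,\ p\mid N'-m}}
 \nu_0(m)\psi_z(N-m)\psi_z(N'-m)
 \ll\frac X{ap}\cdot\frac{\sigma(N,N')V}{\log^2z},
\end{equation}
since \(\sum1/a\) and \(\sum1/p\) are both \(O(1/\log z)\).

For a prime \(\varpi\), let \(\omega'_\varpi\) be the number of classes occupied
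by \(N,N'\). Majorize the conditions at the primes \(\varpi\in(w,z]\) by upper
bound weights \(\lambda'_d\) of level \(X^{1/10}\), and expand \(\nu_0\). For each
pair \(r,d\), evaluate the conditions at the primes \(\varpi\leq w\) by
\eqref{eq:FL} at level \(X^{1/10}\). The relative error is
\(O(\exp(-\LL/(10\log w)))\). So the left side of \eqref{eq:three} is at most
\[
 \frac{|\mathcal J|}{ap}\biggl\{
 \prod_{\varpi\leq w}\Bigl(1-\frac{\omega'_\varpi}\varpi\Bigr)
 \sum_r\xi_rg(r)\sum_d\lambda'_dg'(d)+O\bigl(e^{-\sqrt\LL}\bigr)\biggr\},
\]
where \(g(\varpi)=\one_{\varpi\nmid NN'}/(\varpi-\omega'_\varpi)\) and
\(g'(\varpi)=\omega'_\varpi/\varpi\). We have
\[
 (1-\omega'_\varpi/\varpi)(1-g(\varpi))=1-\omega_\varpi/\varpi .
\]
By \eqref{eq:FL}, the product times the sum over \(r\) is therefore
\(O(\sigma(N,N')V^3)\). As \(h\neq0\) has \(O(\LL)\) prime factors, the sum over
\(d\) is \(O((V\log z)^{-2})\). This proves \eqref{eq:three}, and hence
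\eqref{eq:near}.

\paragraph{Separated scales.}
Put \(L=A'/A\), so that \(w^{200}\leq L\leq2^{MG}\). Then \eqref{eq:param}
holds, with \(P=A'\). Expand \(\nu_0\), and fix \(r\leq w\) and \(N,N'\).

For a given coprime pair \((a,c)\), the conditions \(ab\in I\), \(ab-h\in I\) and
\(r\mid N-ab\) restrict \(b\) to an interval and to one class modulo \(r\). Divide
\((B,4B]\) into \(w^2\) equal subintervals, and divide each of these into classes
modulo \(r\). This cuts \(\beta_A\) into at most \(w^3\) pieces. The pieces do not
depend on \(N,N',a,c\), and each satisfies \eqref{eq:SW} for all moduli up to
\(z^{1/2}\).

The admissible \(b\) form a union of pieces, apart from two incomplete
subintervals. Along the line \(ab-pc=h\), the variable \(b\) advances in steps of
\(c\asymp B/L\). So the incomplete subintervals contain \(O(L/w^2)\) solutions,
for each of the \(O(X/L)\) pairs \((a,c)\). For the complete pieces, we use
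\(|\beta_{A'}(c)|\leq6\) and Proposition~\ref{prop:lines}. Summing over \(r\), we
obtain
\[
 \mathcal C(A,A')\ll_\eps\frac Xw+w\Bigl(\frac X{w^2}+w^3XL^{-1/40}\Bigr)
 \ll\frac Xw . \qedhere
\]
\end{proof}

\subsection{Counting exceptions}

A block has at most \(M^2G^2\) pairs \(A,A'\), and \eqref{eq:far} applies to all
but \(2MG^2\) of them. By \eqref{eq:CSprime}, \eqref{eq:dense} and
Lemma~\ref{lem:pairs},
\[
 \MM(F)\ll_\eps M^{1/2}G\,\sigma X\LL^{-2}.
\]
Summing over the \(O(\LL/(MG))\) blocks gives \eqref{eq:typeII}, and
\eqref{eq:goal} follows.

On the other hand, \(\vartheta(m)W(m)\ll\LL\log\LL\) on \(\mathcal J\). Therefore
\[
 \MM(\one_{\mathbb P})\ll\LL\log\LL\cdot\EE\,r_\pm(|N|),
\]
with the sign of \(\mathcal E\). Since \(\sigma\gg1\), every admissible set
\(\mathcal E\) contains an \(N\) with
\[
 r_\pm(|N|)\gg\frac X{\LL^2\log\LL}.
\]

Take \(c_0\) small enough, and suppose that \(6K\) even integers in \((X,2X]\)
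violate \eqref{eq:count}. Then \(K\) of them fail for the same sign and lie in
the same class modulo \(3\). These integers, or their negatives, form an
admissible set \(\mathcal E\), which is a contradiction. So \((X,2X]\) contains
fewer than \(6K\leq6(2w^{200})^{20M}\) exceptions. Summation over dyadic ranges
proves Theorem~\ref{thm:count}, and with it Theorem~\ref{thm:main}. \qed

\section{Comparison with Goldbach numbers in short intervals}

A bound \(E(X)=o(\log^2X)\) would show that the gaps between consecutive
Goldbach numbers up to \(X\) are \(o(\log^2X)\). This is not known on GRH, where
the best estimate is still of order \(\log^2X\) \cite{Katai,MV,P3}. So the form
of \eqref{eq:main} cannot be improved without progress on that problem, although
there is much room to reduce \(C\).

The two problems use the zeros in the same way. Lemma~\ref{lem:AP} needs
square-root cancellation in \(\mathcal P_\chi(t)\), up to logarithms, because the
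lines have only polylogarithmic length. A zero-free half-plane
\(\operatorname{Re}s>\theta\) with \(\theta>1/2\) would lose a factor
\(P^{2\theta-1}\) at that step.

Two other features limit the method. First, the four factors in \eqref{eq:box}
restrict the prime variable to \(P\leq X^{1/4-\eta}\). This is why we use a
minorant and obtain no asymptotic formula. Second, Lemma~\ref{lem:pairs} gives
no cancellation when \(A'\) is close to \(A\). The saving \(M^{-1/2}\) therefore
costs an exponent \(C\) proportional to \(M\).

\section{AI-use declaration}

This paper was written by an AI system. Its proofs have not been formalized or
refereed.

\end{document}
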